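\documentclass[11pt]{amsart}
\usepackage[margin=2.55cm]{geometry}
\usepackage{mathtools,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\pr}[1]{\mathbb{P}\left[#1\right]}
\newcommand{\esp}[1]{\mathbb{E}\left[#1\right]}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}[1]{\mathbf{1}\left[#1\right]}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\eps}{\varepsilon}

\title{Colourings of Graphs with Few Large Cliques}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hurley and Pirot bounded the chromatic number of a graph in terms of the density of triangles at its vertices. We replace triangles by cliques of any order. If $G$ has maximum degree $\Delta$ and every vertex lies in at most $(\Delta/\rho)^{r-1}$ copies of $K_r$, where $3\le\rho\le\Delta$, we prove that $\chi(G)=O(\Delta\ln(r\ln\rho)/\ln\rho)$, with an absolute implied constant. This is optimal up to a constant factor whenever $(\ln\rho)^{\eps}\le r\le\rho$. In particular, graphs of clique number $\omega\ge(\ln\Delta)^{\eps}$ have chromatic number $O_\eps(\Delta\ln\omega/\ln\Delta)$. For $\omega\ge\ln\Delta$ the best previous bound was $O(\Delta\sqrt{\ln\omega/\ln\Delta})$, and the improvement is new even for the independence number. The proof analyses a random independent set which competes for space with a second set that is allowed to span edges.
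\end{abstract}

\maketitle

\section{Introduction}

A graph of maximum degree $\Delta$ can be coloured greedily with $\Delta+1$ colours, and far fewer suffice if it is locally far from being a clique. By studying uniformly random colourings, Hurley and Pirot \cite{HP} showed that $(1+o(1))\Delta/\ln\frac{\Delta}{d+1}$ colours are enough when every neighbourhood has average degree at most $d=o(\Delta)$. This has the right order of magnitude, as one sees by replacing the vertices of a sparse random graph with cliques. Two questions remain. Can one do better when such large cliques are absent, or rare? And what can be said when the neighbourhoods are dense?

We answer both with a bound in terms of the density of cliques of order $r$, where $r$ may grow with $\Delta$. The following is the simplest case of our main result, Theorem~\ref{thm:main}.

\begin{thm}\label{thm:simple}
There is an absolute constant $C$ such that, for all $r,\Delta\ge3$, every $K_r$-free graph $G$ of maximum degree at most $\Delta$ satisfies
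\[
\chi(G)\le C\Delta\,\frac{\ln(r\ln\Delta)}{\ln\Delta}.
\]
\end{thm}

The proof rests on the following random model. Let $D$ be an integer exceeding a sufficiently large absolute constant, let $H$ be a $K_r$-free graph with $n$ vertices and maximum degree at most $D$, and set
\begin{equation}\label{eq:param}
L\coloneqq\lceil\ln D\rceil,\qquad Q\coloneqq rL^8,\qquad \lambda\coloneqq D^{-9/10},\qquad y\coloneqq\frac{\ln D}{40\ln Q}\le L .
\end{equation}
A \emph{configuration} is a pair $\sigma=(I,S)$ of disjoint subsets of $V(H)$ with $I$ independent. The vertices of $I$ are \emph{hard}, those of $S$ are \emph{soft}, and the others are \emph{vacant}. We write $d_I(x)$ and $d_S(x)$ for the numbers of hard and soft neighbours of $x$. The \emph{weight} of $\sigma$ is
\[
\lambda^{|S|}\,Q^{-e(S)-4e(I,S)},
\]
where $e(S)$ counts the edges inside $S$ and $e(I,S)$ those between $I$ and $S$. Let $\mu$ be the probability distribution proportional to the weight. A random configuration is \emph{in equilibrium at $x$} if, given the states of the vertices outside the closed neighbourhood $N[x]$, its conditional distribution is proportional to the weight. A sample from $\mu$ is in equilibrium at every vertex.

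\begin{lemma}[Exchange Lemma]\label{lem:exchange}
There are functions $\varphi_x$, $x\in V(H)$, from configurations to $[0,D+1]$, such that $\varphi_x$ depends only on the states within distance $2$ of $x$, every configuration satisfies $|S|\le\sum_x\varphi_x$, and every random configuration in equilibrium at $x$ satisfies
\begin{gather}
\esp{\varphi_x}\le\tfrac12\pr{x\in S}+2L^{-7}\left(\pr{x\in I}+1/D\right),\label{eq:ex1}\\
\pr{x\text{ is vacant},\ d_S(x)=0,\ d_I(x)<y}\le D\,\pr{x\in S}.\label{eq:ex2}
\end{gather}
\end{lemma}

Informally, \eqref{eq:ex1} says that soft vertices are much rarer than hard ones, and \eqref{eq:ex2} says that they can only be rare if most vertices have $y$ hard neighbours. To illustrate the method, we deduce the bound on the independence number that corresponds to Theorem~\ref{thm:simple}.

\begin{proof}[Proof that $\alpha(H)\ge yn/(2D)$]
Sample $(I,S)$ from $\mu$, and sum each of \eqref{eq:ex1} and \eqref{eq:ex2} over $x$. For later use we allow an additive error of $2n/D^2$ in each of the two sums. The first gives
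\[
\E|S|\le\tfrac12\E|S|+2L^{-7}(\E|I|+n/D)+2n/D^2,
\]
so $\E|S|\le5L^{-7}(\E|I|+n/D)$. A vertex with $d_I(x)<y$ is hard, or is soft, or has a soft neighbour, or satisfies the event in \eqref{eq:ex2}. The expected number of such vertices is thus at most $\E|I|+(2D+1)\E|S|+2n/D^2$, and so
\begin{equation}\label{eq:dom}
\esp{\#\{x\in V(H):d_I(x)<y\}}\le L^{-6}\left(n+D\,\E|I|\right).
\end{equation}
Hence $D\,\E|I|\ge\E\sum_xd_I(x)\ge y\left(n-L^{-6}(n+D\,\E|I|)\right)$, which implies $\E|I|\ge yn/(2D)$.
\end{proof}

Two further steps lead to a colouring. We replace $\mu$ by a distribution that can be sampled with only local information, so that the Lov\'asz Local Lemma applies. We then use Brouwer's fixed point theorem to turn \eqref{eq:dom}, which is an average over the vertices, into a guarantee for each vertex.

\subsection{Organisation of Paper}
Section~\ref{sec:context} states our results, compares them with earlier work, and describes what is left open. In Section~\ref{sec:tech} we prove the Exchange Lemma (Subsection~\ref{sec:exchange}), carry out the two steps above (Subsections~\ref{sec:sampling} and~\ref{sec:fixed}), deduce the main theorem (Subsection~\ref{sec:proof}), and construct graphs showing that it is sharp (Subsection~\ref{sec:constr}). The Appendix records the standard tools that we use and two short deductions.

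\section{Context and Statement of Results}\label{sec:context}

Graphs are finite and simple. We write $\alpha(G)$, $\omega(G)$, $\chi(G)$ and $\chi_\ell(G)$ for the independence, clique, chromatic and list chromatic numbers. The parameter $r$ is an integer, while $\Delta$ and $\rho$ may be real. For a function $g$ on vertices and a vertex set $A$, we put $g(A)\coloneqq\sum_{v\in A}g(v)$.

\subsection{Local Density}
Johansson \cite{Joh} proved that triangle-free graphs satisfy $\chi_\ell=O(\Delta/\ln\Delta)$, and Molloy \cite{Mol} obtained the leading constant $1$. If every vertex lies in at most $\Delta^2/f$ triangles, where $2\le f\le\Delta^2$, then $\chi=O(\Delta/\ln f)$ by a theorem of Alon, Krivelevich and Sudakov \cite{AKS}, which Vu \cite{Vu} extended to lists. After work of Davies, Kang, Pirot and Sereni \cite{DKPS}, the main theorem of \cite{HP} sharpened this to $\chi_\ell\le(1+o(1))\Delta/\ln\min\{f,\Delta\}$. The hypothesis of these results is the case $r=3$, $f=\rho^2$ of the following.

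\begin{definition}
A graph is \emph{$(\Delta,r,\rho)$-sparse} if its maximum degree is at most $\Delta$ and each of its vertices lies in at most $(\Delta/\rho)^{r-1}$ copies of $K_r$.
\end{definition}

Dhawan \cite{Dha} studied this condition for general $r$. For $\rho=\Delta^{1-\eps}$ his bound is $\chi=O(\eps\Delta+r\Delta\ln\ln\Delta/\ln\Delta)$. Our main result is part (i) of the next theorem.

\begin{thm}\label{thm:main}
Let $r\ge3$ and $3\le\rho\le\Delta$, and let $G$ be $(\Delta,r,\rho)$-sparse. Then
\begin{enumerate}
\item[(i)] $\displaystyle\chi(G)\le C\Delta\,\frac{\ln(r\ln\rho)}{\ln\rho}$, where $C$ is an absolute constant;
\item[(ii)] $\chi(G)\le C_r\Delta/\ln\rho$, where $C_r$ depends only on $r$.
\end{enumerate}
\end{thm}

Theorem~\ref{thm:simple} follows from (i) with $\rho=\Delta$. Part (ii) is a by-product. It follows from Theorem~\ref{thm:oai} below by random sparsification in the spirit of \cite{AKS}. The proof of (i) does not use Theorem~\ref{thm:oai}.

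In the setting of \cite{HP}, part (i) improves on the bound $\Delta/\ln f$ by an unbounded factor as soon as $\ln f\cdot\ln(\omega(G)\ln\Delta)=o(\ln\Delta)$. Indeed, a graph which needs $\Omega(\Delta/\ln f)$ colours must contain a clique of order $\Delta^{\Omega(1/\ln f)}/\ln\Delta$.

\subsection{Graphs Without Large Cliques}
For $K_r$-free graphs on $n$ vertices, Shearer \cite{She} proved $\alpha=\Omega(n\ln\Delta/(r\Delta\ln\ln\Delta))$. For large $r$, Bansal, Gupta and Guruganesh \cite{BGG} obtained $\alpha=\Omega\big(\frac n\Delta\sqrt{\ln\Delta/\ln r}\big)$. The colouring analogue of the first bound is due to Johansson and Molloy (see \cite{Mol}), and that of the second to Bonamy, Kelly, Nelson and Postle \cite{BKNP}. With the constants of \cite{DKPS}, they read
\begin{equation}\label{eq:old}
\chi\le(1+o(1))\,\Delta\min\left\{\frac{(\omega-2)\ln\ln\Delta}{\ln\Delta},\ 5\sqrt{\frac{\ln(\omega-1)}{\ln\Delta}}\right\}\qquad(\omega\ge3).
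\end{equation}
For fixed $r$ the factor $\ln\ln\Delta$ was recently removed by OpenAI, first for independent sets \cite{OAI1} and then for colourings, including correspondence colourings \cite{OAI2}.

\begin{thm}[\cite{OAI2}; \cite{Joh} for $r=3$]\label{thm:oai}
For each fixed $r\ge3$, $K_r$-free graphs of maximum degree at most $D$ have chromatic number $O_r(D/\ln D)$ as $D\to\infty$.
\end{thm}

The best dependence on $r$ that we know from this approach is linear. Kang proved $\alpha=\Omega(n\ln\Delta/(r\Delta))$, as reported by Davies, Dhawan, Methuku, Nguyen and Seo \cite{DDMNS}, who extend this to fractional colourings. These bounds are no better than the greedy one once $r\ge\ln\Delta$.

The bound of Theorem~\ref{thm:simple} is of smaller order than \eqref{eq:old} whenever $\omega\to\infty$ and $\omega=\Delta^{o(1)}$. If moreover $\omega/\ln\ln\Delta\to\infty$, it also improves all of the above bounds on independent sets and fractional colourings. For $\omega\ge\ln\Delta$, the factor saved over the greedy bound is, up to a constant, the square of what was known.

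The authors of \cite{BKNP} asked for the least $g(c)$ such that $\omega\le\Delta^{1/g(c)}$ forces $\chi_\ell\le\Delta/c$ for large $\Delta$, and placed it between a linear and a quadratic function of $c$. With $\chi$ in place of $\chi_\ell$, Theorem~\ref{thm:simple} shows that the answer is linear.

As in \cite{HP}, we can also bound the number of colourings from below.

\begin{corollary}\label{cor:count}
Let $\eps\in(0,1)$, let $\Delta$ be large in terms of $\eps$, and let $G$ be an $n$-vertex $K_r$-free graph of maximum degree at most $\Delta$. If $k\ge\frac{4C}{\eps}\Delta\ln(r\ln\Delta)/\ln\Delta$, then $G$ has at least $(\Delta^{1-\eps}/2)^n$ proper $k$-colourings.
\end{corollary}

\subsection{Sharpness}

\begin{thm}\label{thm:lower}
There is an absolute constant $c>0$ such that, whenever $3\le r\le\rho\le\Delta$, some $(\Delta,r,\rho)$-sparse graph $G$ satisfies
\[
\chi(G)\ge\frac{|V(G)|}{\alpha(G)}\ge c\Delta\,\frac{\ln r}{\ln\rho}.
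\]
If $\rho=\Delta$, then $G$ can be chosen $K_r$-free.
\end{thm}

For $r\le\rho$, the largest chromatic number of a $(\Delta,r,\rho)$-sparse graph is therefore $\Theta(\Delta\ln r/\ln\rho)$ if $r\ge(\ln\rho)^\eps$ for a fixed $\eps>0$, and also if $r$ is bounded. Moreover, the constant in Theorem~\ref{thm:oai} must grow at least logarithmically in $r$. We expect the following.

\begin{conj}
For all $r\ge3$ and $3\le\rho\le\Delta$, every $(\Delta,r,\rho)$-sparse graph satisfies $\chi_\ell=O(\Delta\ln r/\ln\rho)$, with an absolute implied constant.
\end{conj}

We fall short of this in two respects. When $r\to\infty$ but $r=(\ln\rho)^{o(1)}$, Theorem~\ref{thm:main}(i) exceeds the lower bound by a factor of order $\ln\ln\rho/\ln r$. In addition, our proof uses fresh colours at each stage, so it does not apply to lists. For $r=3$ we recover neither the leading constant nor the local list sizes of \cite{HP}.

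\section{Technical Results and Selected Proofs}\label{sec:tech}

We keep the notation \eqref{eq:param}. Unless we say otherwise, inequalities that require $D$ to be large hold beyond an absolute threshold, independent of $r$.

\subsection{The Exchange Lemma}\label{sec:exchange}
Conditioning a random independent set on everything outside a neighbourhood is an idea of Shearer \cite{She} and Alon \cite{Alon}, and underlies the local occupancy method \cite{DKPS}. Penalising edges rather than forbidding them is also a feature of the potential used in \cite{Dav,OAI1}. Here we use both kinds of constraint in one model. The point is that an edge between a hard and a soft vertex can typically be exchanged for a much cheaper edge between two soft vertices, so such mixed edges are rare.

For a vertex $u$ that is vacant in $\sigma$, let
\[
h_\sigma(u)\coloneqq Q^{-4d_S(u)}\one{d_I(u)=0},\qquad s_\sigma(u)\coloneqq\lambda Q^{-d_S(u)-4d_I(u)} .
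\]
These are the factors by which the weight changes when $u$ is made hard or soft. We set both to $0$ when $u$ is not vacant, so both always lie in $[0,1]$. Write $\sigma-u$ for the configuration obtained by making $u$ vacant.

Suppose that $\sigma$ is in equilibrium at $x$, and that $u_1,\dots,u_j\in N[x]$ are distinct and pairwise non-adjacent. Comparing weights shows that, for every function $g$,
\begin{equation}\label{eq:ins}
\esp{\one{u_1,\dots,u_j\in I}\,g(\sigma-u_1-\dots-u_j)}=\esp{h_\sigma(u_1)\cdots h_\sigma(u_j)\,g(\sigma)},
\end{equation}
and likewise with $S$ and $s_\sigma$ in place of $I$ and $h_\sigma$. This is a finite form of the Georgii--Nguyen--Zessin identity.

\begin{proof}[Proof of Lemma~\ref{lem:exchange}]
On the event in \eqref{eq:ex2} we have $s_\sigma(x)\ge\lambda Q^{-4y}=1/D$. Since $\pr{x\in S}=\esp{s_\sigma(x)}$, this proves \eqref{eq:ex2}.

Write $d(x)\coloneqq d_I(x)+d_S(x)$, and define $\varphi_x\coloneqq a_x+b_x+c_x+e_x$, where
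\begin{align*}
a_x&\coloneqq\one{x\in I\cup S,\ d(x)>L}\cdot d(x),\\
b_x&\coloneqq\one{x\in S,\ d(x)\le L}\cdot\#\{v\in N(x)\cap I: s_{\sigma-v}(N(x))>Q^2\},\\
c_x&\coloneqq\one{x\in I,\ d(x)\le L}\cdot\#\{u\in N(x)\cap S: s_{\sigma-x}(N(u)\cap N(x))\le Q^2\},\\
e_x&\coloneqq\one{x\in S,\ d_I(x)=0}.
\end{align*}
These depend only on the states within distance $2$ of $x$. At most one of $a_x,b_x,c_x$ is non-zero, so $\varphi_x\le D+1$. Every edge $uv$ with $u\in S$ and $v\in I$ is counted by one of $a_u,a_v,b_u,c_v$, and every soft vertex $u$ in no such edge is counted by $e_u$. Thus $|S|\le\sum_x\varphi_x$. Now assume equilibrium at $x$. We bound the four expectations in turn, using $Q^L\ge D^4$.

\smallskip\noindent\emph{The term $a_x$.}
If $d(x)>L$, then $h_\sigma(x)+s_\sigma(x)\le2Q^{-L}$. By \eqref{eq:ins},
\begin{equation}\label{eq:a}
\esp{a_x}\le2DQ^{-L}\le D^{-2}.
\end{equation}

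\noindent\emph{The term $b_x$.}
Let $F$ be the event that $x\in S$ and $d(x)<L$, and put $h\coloneqq h_\sigma(N(x))$ and $s\coloneqq s_\sigma(N(x))$. Applying \eqref{eq:ins} to each $v\in N(x)$ gives
\[
\esp{b_x}=\esp{\one{F}\,h\,\one{s>Q^2}}\le\esp{\one{F}\left(h\,\one{h>Q}+s/Q\right)}.
\]
Let $P$ be the sum of $h_\sigma(v)h_\sigma(v')$ over the ordered pairs of distinct non-adjacent $v,v'\in N(x)$. Since $H$ is $K_r$-free and $h_\sigma\le1$, the Motzkin--Straus inequality (Lemma~\ref{lem:MS}) gives $h^2\le r(P+h)$. This is our only use of the clique hypothesis on $H$. If $h>Q\ge2r$, it yields $h^2\le2rP$, and hence $h\le2rP/Q$. By \eqref{eq:ins},
\begin{align*}
\esp{\one{F}P}&=\esp{\one{x\in S,\ d(x)\le L+1}\,d_I(x)(d_I(x)-1)}\le(L+1)^2\,\pr{x\in S},\\
\esp{\one{F}s}&=\esp{\one{x\in S,\ d(x)\le L}\,d_S(x)}\le L\,\pr{x\in S}.
\end{align*}
Therefore
\begin{equation}\label{eq:b}
\esp{b_x}\le\frac{2r(L+1)^2+L}{Q}\,\pr{x\in S}\le\tfrac12\pr{x\in S}.
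\end{equation}

\noindent\emph{The term $c_x$.}
For a configuration $\tau$ in which $x$ is vacant, let
\[
Z_\tau\coloneqq\{u\in N(x):s_\tau(N(u)\cap N(x))\le Q^3\},\qquad \zeta(\tau)\coloneqq s_\tau(Z_\tau)\le D .
\]
Making a soft vertex $u$ vacant multiplies the soft factor of each of its neighbours by $Q$. So every $u$ counted by $c_x$ belongs to $Z_{\sigma-x-u}$. Also $s_\sigma=Q^{-4}s_{\sigma-x}$ on $N(x)$ when $x$ is hard. Applying \eqref{eq:ins} first to each $u\in N(x)$, and then to $x$, we get
\[
\esp{c_x}\le Q^{-4}\,\esp{\one{x\in I,\ d(x)\le L}\,\zeta(\sigma-x)}\le\frac{4L}{Q}\,\pr{x\in I}+D\,\pr{F'},
\]
where $F'$ is the event that $x$ is vacant, $d(x)\le L$ and $\zeta(\sigma)>4LQ^3$.

Let $P'$ be the sum of $s_\sigma(u_1)\cdots s_\sigma(u_L)$ over the ordered $L$-tuples of distinct, pairwise non-adjacent vertices of $N(x)$. On $F'$, choose such a tuple inside $Z_\sigma$ one vertex at a time. Each choice excludes vertices of total $s_\sigma$-value at most $Q^3+1$, so a total value of at least $2LQ^3$ is available at every step. Hence $P'\ge(2LQ^3)^L$ on $F'$. On the other hand, \eqref{eq:ins} gives
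\[
\esp{\one{d(x)\le L}P'}\le\esp{\one{d(x)\le2L}\,d_S(x)^L}\le(2L)^L .
\]
Thus $\pr{F'}\le Q^{-3L}$, and
\begin{equation}\label{eq:c}
\esp{c_x}\le\tfrac43L^{-7}\,\pr{x\in I}+D^{-2}.
\end{equation}

\noindent\emph{The term $e_x$.}
If $x$ is vacant and $d_I(x)=0$, then $s_\sigma(x)=\lambda t$ and $h_\sigma(x)=t^4$, where $t=Q^{-d_S(x)}$. Considering separately $t\ge D^{-1/5}$ and $t<D^{-1/5}$, we see that $\lambda t\le D^{-1/10}(t^4+1/D)$. By \eqref{eq:ins},
\begin{equation}\label{eq:e}
\esp{e_x}\le D^{-1/10}\left(\pr{x\in I}+1/D\right).
\end{equation}
Adding \eqref{eq:a}--\eqref{eq:e} proves \eqref{eq:ex1}.
\end{proof}

\subsection{Local sampling}\label{sec:sampling}
The distribution $\mu$ may have long-range correlations. However, \eqref{eq:dom} needs only approximate equilibrium, which a Markov chain can reach long before it mixes. Liu, Mohanty, Raghavendra, Rajaraman and Wu \cite{LMRRW} used this principle to find independent sets in triangle-free graphs; see also Davies and Tan \cite{DT} for dynamics that resample neighbourhoods.

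Fix a prime $T$ with $D^{11}\le T\le2D^{11}$. The \emph{resampling process} on $H$ starts with all vertices vacant. In each round, every vertex wakes independently with probability $D^{-4}$, and it is \emph{selected} if it is the only awake vertex within distance $3$ of itself. If $A$ is the set of selected vertices, the states on $N[A]\coloneqq\bigcup_{x\in A}N[x]$ are then resampled from $\mu$, conditionally on all other states.

Let $\partial x$ be the set of vertices at distance exactly $2$ from $x$. The sets $N[x]$, $x\in A$, are disjoint and have no edges between them. So they are resampled independently, and the law used on $N[x]$ depends only on the states on $\partial x$. We attach the randomness used for this to $x$. After $t$ rounds, the state of a vertex then depends only on the graph and the random choices within distance $4t$ of it.

\begin{lemma}\label{lem:sampling}
Let $t$ be uniform on $\{0,\dots,T-1\}$. The configuration obtained after $t$ rounds of the resampling process satisfies \eqref{eq:dom}.
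\end{lemma}

\begin{proof}
For a distribution $\nu$ on configurations, let $\nu^A$ be the result of resampling $N[A]$. Let $\eta_x(\nu)$ be the total variation distance between the marginals of $\nu$ and $\nu^{\{x\}}$ on $N[x]\cup\partial x$. Write $\KL$ for relative entropy and $\mathrm H$ for entropy. If $A$ is a possible selected set and $\sigma$ has law $\nu$, then
\begin{align*}
\KL(\nu\|\mu)-\KL(\nu^A\|\mu)
&=-\mathrm H\big(\sigma_{N[A]}\mid\sigma_{V(H)\setminus N[A]}\big)-\sum_{x\in A}\esp{\ln\mu(\sigma_{N[x]}\mid\sigma_{\partial x})}\\
&\ge\sum_{x\in A}\Big(-\mathrm H\big(\sigma_{N[x]}\mid\sigma_{\partial x}\big)-\esp{\ln\mu(\sigma_{N[x]}\mid\sigma_{\partial x})}\Big)\\
&\ge2\sum_{x\in A}\eta_x(\nu)^2 .
\end{align*}
The first line is the chain rule. The second holds because entropy is subadditive and is reduced by conditioning. Each summand in the second line is the relative entropy between the two marginals defining $\eta_x(\nu)$, so the third line is Pinsker's inequality.

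Let $\nu_t$ be the law after $t$ rounds. Each vertex is selected with probability at least $D^{-4}/2$. By convexity of relative entropy,
\[
\KL(\nu_{t+1}\|\mu)\le\KL(\nu_t\|\mu)-D^{-4}\sum_x\eta_x(\nu_t)^2 .
\]
All weights are at most $1$, and the initial configuration has weight $1$, so $\KL(\nu_0\|\mu)\le n\ln3$. Summing over $t$ and applying the Cauchy--Schwarz inequality gives
\[
\frac1T\sum_{t=0}^{T-1}\sum_x\eta_x(\nu_t)\le n\sqrt{D^4\ln3/T}\le n/D^3 .
\]
The law $\nu_t^{\{x\}}$ is in equilibrium at $x$. Each of \eqref{eq:ex1} and \eqref{eq:ex2} bounds the expectation of a function of the states on $N[x]\cup\partial x$ whose range has length at most $2D$. So both hold under $\nu_t$ up to an error of $2D\eta_x(\nu_t)$. After averaging over $t$ and summing over $x$, the error is at most $2n/D^2$, which is what we allowed when deriving \eqref{eq:dom}.
\end{proof}

\subsection{Covering every vertex}\label{sec:fixed}
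In this subsection and in Lemma~\ref{lem:halve}, we assume that $G$ is $(\Delta,r,\rho)$-sparse with vertex set $V\neq\emptyset$, that $D^{30}\le\rho\le\Delta$, and that $y\ge1$. Set
\[
\theta\coloneqq\frac{D}{2\Delta},\qquad p\coloneqq\frac{y}{100\Delta},\qquad\text{so that}\quad Dp=\frac{\theta y}{50}.
\]
Given $z\in[0,1]^V$, let $R$ contain each $v\in V$ independently with probability $\theta z_v$. Obtain $H$ from $G[R]$ by deleting all vertices that have more than $D$ neighbours in $R$ or lie in a copy of $K_r$ in $G[R]$. Given $v\in R$, the first event has probability at most $2/D$ by Chebyshev's inequality, and the second has probability at most $(\theta\Delta/\rho)^{r-1}\le1/4$. Hence
\begin{equation}\label{eq:survive}
\pr{v\in V(H)}\ge\theta z_v/2 .
\end{equation}
Let $I(z)$ be the set of hard vertices produced by Lemma~\ref{lem:sampling} on $H$, and let $p_v(z)\coloneqq\pr{v\in I(z)}$. This is a polynomial in $z$, and $p_v(z)\le\theta z_v$.

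We will raise each $z_v$ until $p_v(z)$ reaches $p$. The next lemma shows that few vertices hit the ceiling $z_v=1$.

\begin{lemma}\label{lem:ceiling}
Suppose that $p_v(z)\le p$ for all $v\in V$. Then $U\coloneqq\{v:z_v=1\}$ and $W\coloneqq\{v:z_v>0\}$ satisfy $|U|\le L^{-4}|W|$.
\end{lemma}

\begin{proof}
Let $M\coloneqq\sum_{v\in U\cap V(H)}|N(v)\cap I(z)|$. By \eqref{eq:survive}, and by \eqref{eq:dom} applied conditionally on $H$,
\[
\esp{M}\ge y\left(\theta|U|/2-L^{-6}(\theta+Dp)|W|\right)\ge y\theta\left(|U|/2-L^{-5}|W|\right).
\]
Conversely, $M\le\sum_{u\in I(z)}B_u$, where $B_u\coloneqq|N(u)\cap U\cap R|$. The variable $B_u$ is binomial and is independent of the event $u\in R$. Its mean $m_u$ satisfies $\E\,\mathrm e^{B_u}\le\mathrm e^{2m_u}$, and $\sum_um_u\le\theta\Delta|U|$. From $B_u\le2m_u+\sqrt D+\mathrm e^{B_u-2m_u-\sqrt D}$ and $I(z)\subseteq R$ we obtain
\[
\esp{\one{u\in I(z)}B_u}\le p\big(2m_u+\sqrt D\big)+\theta\,\mathrm e^{-\sqrt D}.
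\]
Summing over $u\in W$ gives $\esp M\le y\theta\big(|U|/50+|W|/\sqrt D\big)$. The lemma follows on comparing the two bounds.
\end{proof}

\begin{definition}\label{def:local}
A random set $X\subseteq V$ is \emph{local} if it is determined by a \emph{seed}, uniform on a set of size $4T^2$, and by random variables attached to the vertices, all mutually independent, in such a way that
\begin{itemize}
\item given the seed, the event $v\in X$ depends only on the variables within distance $6T$ of $v$ in $G$;
\item $X$ is a subset of a random set $R^*$ which contains each vertex independently, with probability at most $3\theta$.
\end{itemize}
\end{definition}

To deal with the exceptional set $U$ of Lemma~\ref{lem:ceiling}, we give each vertex a priority and run a separate process on each band of priorities. Conflicts are settled in favour of the higher band. A fixed point argument chooses the priorities so that no vertex is left out.

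\begin{proposition}\label{prop:cover}
There is a local random independent set $X$ of $G$ with $\pr{v\in X}\ge p/8$ for every $v\in V$.
\end{proposition}

\begin{proof}
Let $\Pi$ be the set of probability vectors $\pi$ on $V$ all of whose entries are at least $1/(2|V|)$. Fix a continuous $\psi\colon\mathbb R\to[0,1]$ that equals $1$ on $[0,1]$ and vanishes outside $(-1,2)$. The indices $i,j$ range over the integers in $[-\log_L(2|V|)-2,\,1]$. Given $\pi\in\Pi$ and a vector $z^i\in[0,1]^V$ for each $i$, define
\begin{equation}\label{eq:phi}
\Phi_v\coloneqq\max\Big\{0,\ 1-\frac1p\sum_ip_v(z^i)\Big\}+\frac pL\sum_{u\in N(v)}\frac{\pi_u}{\pi_v}\qquad(v\in V).
\end{equation}
Consider the map which simultaneously replaces $\pi$ by the point of $\Pi$ nearest to $\pi+\Phi$ in Euclidean distance, and each $z^i_v$ by the point of $[0,\psi(\log_L\pi_v-i)]$ nearest to $z^i_v+p-p_v(z^i)$. It is a continuous map from a compact convex set to itself, so it has a fixed point by Brouwer's theorem. At this point the following hold.
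\begin{enumerate}
\item[(a)] $p_v(z^i)\le p$ for all $v$ and $i$. Indeed, $p_v(z^i)>p$ would force $z^i_v=0$, and then $p_v(z^i)=0$.
\item[(b)] If $p_v(z^i)<p$, then $z^i_v=\psi(\log_L\pi_v-i)$.
\item[(c)] $\langle\Phi,\pi'\rangle\le\langle\Phi,\pi\rangle$ for all $\pi'\in\Pi$.
\end{enumerate}
Let $U_i\coloneqq\{v:z^i_v=1\}$ and $W_i\coloneqq\{v:z^i_v>0\}$. Every $v\in W_i$ satisfies $L^{i-1}<\pi_v<L^{i+2}$. So a vertex lies in at most three of the sets $W_i$, and in at most one for each residue of $i$ modulo $4$.

We claim that $\Phi_v\le1/4$ for all $v$. If the first term of \eqref{eq:phi} is positive, then (b) gives $v\in U_i$ for $i=\lfloor\log_L\pi_v\rfloor$. By (a) and Lemma~\ref{lem:ceiling},
\[
\langle\Phi,\pi\rangle\le\sum_iL^{i+1}|U_i|+\frac{p\Delta}L\le L^{-2}\sum_iL^{i-1}|W_i|+\frac1{100}\le\frac3{L^2}+\frac1{100}\le\frac18 .
\]
For each $v$ there is $\pi'\in\Pi$ with $\pi'_v\ge1/2$. Since $\Phi\ge0$, the claim follows from (c).

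Let the seed $(\xi_1,\xi_2,\xi_3)$ be uniform on $\mathbb Z_T\times\mathbb Z_T\times\mathbb Z_4$. For each $i$, let $I_i$ be a copy of $I(z^i)$ whose number of rounds is $\xi_1+i\xi_2\bmod T$, all other random choices being independent for different $i$. Put $v$ in $X$ if, for some $i\equiv\xi_3\pmod4$, we have $v\in I_i$ and no neighbour of $v$ lies in a set $I_j$ with $j>i$ and $j\equiv i\pmod 4$. Then $X$ is an independent set. It is local, with $R^*$ the union of the sets $R$ used for the various $i$.

Suppose that $p_v(z^i)>0$, and that $u\in N(v)\cap W_j$ with $j\ge i+4$. Then $\pi_u/\pi_v>L^{j-i-3}$. If $j-i<T$, then $I_i$ and $I_j$ are independent random variables because $T$ is prime, so $\pr{u\in I_j\mid v\in I_i}\le p$. If $j-i\ge T$, this probability is still at most $\theta\le50Dp\le pL^{T-4}$, as the set $R$ used for $I_j$ is independent of $I_i$. In both cases
\[
\pr{u\in I_j\mid v\in I_i}\le pL^{j-i-4}\le\frac pL\cdot\frac{\pi_u}{\pi_v}.
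\]
Summing over $u\in N(v)$, we see that, given $v\in I_i$ and $\xi_3\equiv i$, the vertex $v$ is omitted from $X$ with probability at most $\Phi_v\le1/4$. The claim also gives $\sum_ip_v(z^i)\ge3p/4$. Hence $\pr{v\in X}\ge\frac14\cdot\frac34\cdot\frac{3p}4\ge\frac p8$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{lemma}\label{lem:halve}
Let $X$ be a local random set with $\pr{v\in X}\ge\gamma$ for all $v\in V$, where $1/(800\Delta)\le\gamma\le D/\Delta$. Then there is a family of at most $8/\gamma$ possible values of $X$ whose deletion leaves a graph of maximum degree at most $\Delta/2$.
\end{lemma}

\begin{proof}
Call a set \emph{small at $v$} if it contains at most $5D$ neighbours of $v$. For $u\in N(v)$, the variable $B\coloneqq|R^*\cap N(v)\setminus\{u\}|$ is a sum of independent indicators with mean at most $3D/2$. So $\E\,\mathrm e^B\le\mathrm e^{3D}$ and $\pr{B\ge5D}\le\mathrm e^{-2D}$. It follows that
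\begin{equation}\label{eq:small}
\pr{u\in X\text{ and $X$ is small at }v}\ge\gamma-3\theta\,\mathrm e^{-2D}\ge\gamma/2 .
\end{equation}
Since $T^2\le4D^{22}\le1/\gamma$, there is a multiple $m$ of $4T^2$ in $[4/\gamma,8/\gamma]$. Generate sets $X_1,\dots,X_m$ by the rule for $X$, with independent vertex variables but with prescribed seeds, using each value of the seed equally often.

Let $Y_v$ count the neighbours of $v$ that lie in no $X_k$ which is small at $v$. By \eqref{eq:small}, $\esp{Y_v}\le\Delta\mathrm e^{-m\gamma/2}\le\Delta/4$. The sets $X_k$ are mutually independent, and changing one of them changes $Y_v$ by at most $5D$. As $m\le6400\Delta$, Lemma~\ref{lem:mcd} gives
\[
\pr{Y_v>\Delta/2}\le\exp\left(-\frac{2(\Delta/4)^2}{25D^2m}\right)\le\exp(-\Delta/D^3).
\]
This event depends only on the variables within distance $6T+1$ of $v$. It is therefore mutually independent of all but fewer than $\Delta^{13T}$ of the other such events. Since $T\le2D^{11}$ and $D^{30}\le\Delta$, we have $2+13T\ln\Delta\le\Delta/D^3$. By the Local Lemma (Lemma~\ref{lem:lll}), with positive probability $Y_v\le\Delta/2$ for every $v$.
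\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) If $\rho$ is below an absolute constant, the greedy bound suffices. Otherwise $D\coloneqq\lfloor\rho^{1/60}\rfloor$ is large, and \eqref{eq:param} gives $y=\Omega(\ln\rho/\ln(r\ln\rho))$. If $y<1$, the greedy bound again suffices, so assume that $y\ge1$.

Put $\Delta_j\coloneqq2^{-j}\Delta$ and $\rho_j\coloneqq2^{-j}\rho$. We colour in stages $j=0,1,\dots$, so that at the start of stage $j$ the uncoloured vertices induce a graph of maximum degree at most $\Delta_j$. This graph is $(\Delta_j,r,\rho_j)$-sparse. Provided that $\rho_j\ge\sqrt\rho$, we have $D^{30}\le\rho_j\le\Delta_j$. We may then apply Proposition~\ref{prop:cover} to it, followed by Lemma~\ref{lem:halve} with $\gamma=y/(800\Delta_j)$. This provides at most $6400\Delta_j/y$ independent sets, and we complete the stage by giving each of them a new colour.

Once $\rho_j<\sqrt\rho$, the remaining graph has maximum degree less than $\Delta/\sqrt\rho$, and we colour it greedily. The total number of colours is at most
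\[
\frac{12800\Delta}y+\frac{2\Delta}{\sqrt\rho}=O\left(\Delta\,\frac{\ln(r\ln\rho)}{\ln\rho}\right).
\]

(ii) We may assume that $\rho$ is large in terms of $r$, so that $y\ge1$. Proceed in the same way, but apply Lemma~\ref{lem:halve} to $X=V(H)$, where $H$ is the random subgraph of Subsection~\ref{sec:fixed} with $z\equiv1$. This set is local, and by \eqref{eq:survive} we may take $\gamma=D/(4\Delta_j)$. Stage $j$ then removes at most $32\Delta_j/D$ sets. By Theorem~\ref{thm:oai}, each can be coloured with $O_r(D/\ln D)$ colours. The total is $O_r(\Delta/\ln\rho)$.
\end{proof}

\subsection{Constructions}\label{sec:constr}
For large clique numbers, dense Ramsey graphs already give lower bounds of the right order, as observed in \cite{BKNP} for $\omega=\Delta^{\Omega(1)}$. To cover every clique number, we take the conflict graph of a random system of conjunctions, in the manner of Feige, Goldwasser, Lov\'asz, Safra and Szegedy \cite{FGLSS}.

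\begin{proposition}\label{prop:constr}
For every integer $q\ge2$ and every real $d\ge q$, there is a graph $F$ of maximum degree at most $d$ with $\omega(F)\le q$ and $|V(F)|/\alpha(F)\ge d\ln q/(200\ln d)$.
\end{proposition}

\begin{proof}
Let $k\coloneqq\lceil2\ln d/\ln q\rceil\le3\ln d/\ln q$. Take $k$ disjoint groups of $M$ variables each, where $M\to\infty$, and take $n\coloneqq\lfloor dM/(4k)\rfloor$ vertices. Each vertex picks one variable from each group and a value in $\{1,\dots,q\}$ for it, all uniformly and independently. Two vertices are adjacent if they give different values to a variable that they have both picked.

The vertices of an independent set all agree with a single assignment of values to the $kM$ variables. Each vertex agrees with a given assignment with probability $q^{-k}$, and $\mathrm en/(4M)\le d\le q^{k/2}$. Hence an independent set of size $4M$ exists with probability at most
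\[
q^{kM}\left(\frac{\mathrm en}{4M}\,q^{-k}\right)^{4M}\le q^{-kM}=o(1).
\]

Each vertex has expected degree at most $d/4$. By two applications of Markov's inequality, with probability at least $1/2$ no more than $n/2$ vertices have degree above $d$. Call a pair of vertices \emph{bad} if they share two variables, and a triple \emph{bad} if its three pairs share variables in three different groups. The expected number of bad pairs and triples is at most $(nk/M)^2+(nk/M)^3$, which is bounded as $M\to\infty$. Delete all vertices that have degree above $d$ or lie in a bad pair or triple. With positive probability the resulting graph $F$ has at least $n/4$ vertices and $\alpha(F)<4M$. Then $|V(F)|/\alpha(F)\ge d/(65k)$ for large $M$.

In a clique of $F$, any two vertices share exactly one variable. Since there is no bad triple, every other vertex of the clique picks this variable too. The values that they give it are pairwise distinct, so $\omega(F)\le q$.
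\end{proof}

\begin{thebibliography}{LMRRW24}

\bibitem[Alo96]{Alon} N. Alon. Independence numbers of locally sparse graphs and a Ramsey type problem. \emph{Random Structures Algorithms} 9 (1996), 271--278.

\bibitem[AKS99]{AKS} N. Alon, M. Krivelevich and B. Sudakov. Coloring graphs with sparse neighborhoods. \emph{J. Combin. Theory Ser. B} 77 (1999), 73--82.

\bibitem[AS16]{AS} N. Alon and J. Spencer. \emph{The Probabilistic Method}. Fourth edition, Wiley, 2016.

\bibitem[BGG15]{BGG} N. Bansal, A. Gupta and G. Guruganesh. On the Lov\'asz theta function for independent sets in sparse graphs. arXiv:1504.04767.

\bibitem[BKNP18]{BKNP} M. Bonamy, T. Kelly, P. Nelson and L. Postle. Bounding $\chi$ by a fraction of $\Delta$ for graphs without large cliques. arXiv:1803.01051.

\bibitem[Dav26]{Dav} E. Davies. Random independent sets and local sparsity. arXiv:2609.04654.

\bibitem[DDMNS26]{DDMNS} E. Davies, A. Dhawan, A. Methuku, H. Nguyen and J. Seo. Fractional colorings of $K_r$-free graphs with local demands. arXiv:2611.04297.

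\bibitem[DKPS20]{DKPS} E. Davies, R. J. Kang, F. Pirot and J.-S. Sereni. Graph structure via local occupancy. arXiv:2003.14361.

\bibitem[DT26]{DT} E. Davies and B. Tan. Large independent sets via neighborhood block dynamics, Glauber dynamics, and local occupancy. arXiv:2611.02483.

\bibitem[Dha24]{Dha} A. Dhawan. Bounds for the independence and chromatic numbers of locally sparse graphs. arXiv:2403.03054.

\bibitem[FGLSS96]{FGLSS} U. Feige, S. Goldwasser, L. Lov\'asz, S. Safra and M. Szegedy. Interactive proofs and the hardness of approximating cliques. \emph{J. ACM} 43 (1996), 268--292.

\bibitem[HP23]{HP} E. Hurley and F. Pirot. Uniformly random colourings of sparse graphs. arXiv:2303.15367.

\bibitem[Joh96]{Joh} A. Johansson. Asymptotic choice number for triangle free graphs. DIMACS technical report, 1996.

\bibitem[LMRRW24]{LMRRW} K. Liu, S. Mohanty, P. Raghavendra, A. Rajaraman and D. X. Wu. Locally stationary distributions: a framework for analyzing slow-mixing Markov chains. \emph{Proc. FOCS}, 2024.

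\bibitem[McD89]{McD} C. McDiarmid. On the method of bounded differences. \emph{Surveys in Combinatorics}, 1989, 148--188.

\bibitem[Mol19]{Mol} M. Molloy. The list chromatic number of graphs with small clique number. \emph{J. Combin. Theory Ser. B} 134 (2019), 264--284.

\bibitem[MS65]{MS} T. S. Motzkin and E. G. Straus. Maxima for graphs and a new proof of a theorem of Tur\'an. \emph{Canad. J. Math.} 17 (1965), 533--540.

\bibitem[OAI26a]{OAI1} OpenAI. A logarithmic independence bound for clique-free graphs. Preprint, github.com/openai/math, September 2026.

\bibitem[OAI26b]{OAI2} OpenAI. Correspondence coloring graphs with a forbidden clique. Preprint, github.com/openai/math, October 2026.

\bibitem[She95]{She} J. B. Shearer. On the independence number of sparse graphs. \emph{Random Structures Algorithms} 7 (1995), 269--271.

\bibitem[Vu02]{Vu} V. H. Vu. A general upper bound on the list chromatic number of locally sparse graphs. \emph{Combin. Probab. Comput.} 11 (2002), 103--111.

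\end{thebibliography}

\appendix

\section{Remaining Proofs and Required Results}

We have used the following three standard results.

\begin{lemma}[\cite{MS}]\label{lem:MS}
Let $g$ be a non-negative function on the vertex set $V$ of a $K_r$-free graph. The sum of $g(u)g(v)$ over the ordered pairs of adjacent vertices is at most $\left(1-\frac1{r-1}\right)g(V)^2$.
\end{lemma}

\begin{lemma}[\cite{McD}]\label{lem:mcd}
Let $Y$ be a function of $m$ independent random variables, such that changing any one of them changes $Y$ by at most $c$. Then $\pr{Y\ge\esp Y+t}\le\exp(-2t^2/(mc^2))$ for all $t>0$.
\end{lemma}

\begin{lemma}[Lov\'asz Local Lemma, see {\cite[Chapter 5]{AS}}]\label{lem:lll}
Consider $n$ events, each mutually independent of all but at most $d\ge1$ of the others, and each of probability at most $1/(\mathrm e(d+1))$. The probability that none occurs is at least $(1-\frac1{d+1})^n$.
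\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $q\coloneqq\lfloor(r+1)/2\rfloor$, so that $2\le q\le r-1$ and $q\ge\sqrt r$. If $\Delta<8\rho^2$, take the graph given by Proposition~\ref{prop:constr} with $d=\Delta$. It is $K_r$-free and $\ln\Delta=O(\ln\rho)$, so it has the required properties. This includes the case $\rho=\Delta$.

Otherwise, take the graph $F$ given by Proposition~\ref{prop:constr} with $d=4\rho^2$. Form $G$ by replacing each vertex with a clique of order $t\coloneqq\lfloor\Delta/(2d)\rfloor\ge\Delta/(4d)$, and each edge with a complete bipartite graph. The maximum degree of $G$ is at most $2dt\le\Delta$.

A copy of $K_r$ through a given vertex of $G$ projects to a clique through a given vertex of $F$. There are at most $(d+1)^{q-1}\le(2d)^{(r-1)/2}$ such cliques, and each accounts for at most $\binom{qt}{r-1}\le(\mathrm et)^{r-1}$ copies. Since $\mathrm et\sqrt{2d}\le\mathrm e\Delta/\sqrt{2d}\le\Delta/\rho$, the graph $G$ is $(\Delta,r,\rho)$-sparse. Finally $\alpha(G)=\alpha(F)$, so
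\[
\frac{|V(G)|}{\alpha(G)}\ge\frac{td\ln q}{200\ln d}\ge\frac{\Delta\ln r}{1600\ln(4\rho^2)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:count}]
Assign each vertex independently and uniformly to one of $m\coloneqq\lceil\Delta^{1-\eps}\rceil$ classes. By the Chernoff bound, a given vertex has more than $2\Delta^\eps$ neighbours in its own class with probability at most $\exp(-\Delta^\eps/3)$. By Lemma~\ref{lem:lll} with $d=\Delta^2$, there are at least $(m/2)^n$ assignments in which this happens at no vertex.

Fix $m$ disjoint palettes, each of $\lfloor2C\Delta^\eps\ln(r\ln\Delta)/(\eps\ln\Delta)\rfloor$ colours. Together they contain at most $k$ colours. For each of the above assignments, Theorem~\ref{thm:simple} colours every class from its own palette. Different assignments give different colourings.
\end{proof}

\end{document}
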